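\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{framework}[theorem]{Framework}
\newtheorem{question}[theorem]{Question}

\def\dfn#1{\textbf{\textit{#1}}}
\def\endofproof{\nobreak\hfill$\blacksquare$\goodbreak\medskip}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\BB{\mathcal{B}}
\def\NN{\mathcal{N}}
\def\TT{\mathcal{T}}
\def\MFI{$\mathcal{MFI}$}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Free Indecomposability, Relative Hyperbolicity and the First $\ell^2$-Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
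We prove a decomposition theorem of Grushko--Stallings type in which the number of ends is replaced by the first $\ell^2$-Betti number $\beta_1$. Let $\Gamma$ be a finitely presented group which is sofic or has the Haagerup property. If $\beta_1(\Gamma)>0$, then $\Gamma$ is hyperbolic relative to proper subgroups. If the finite subgroups of $\Gamma$ have bounded order, there is a canonical such structure, whose peripheral subgroups have $\beta_1=0$ and account for all the higher $\ell^2$-Betti numbers. We deduce that $\beta_1(\Gamma)$ takes the values predicted by the strong Atiyah conjecture. In particular, the first $\ell^2$-Betti number of a finitely presented torsion-free sofic group is an integer.
\end{abstract}

\section{Introduction}

The classical theory of free products has two halves. By the theorems of Grushko and Stallings, a finitely generated torsion-free group is the free product of a free group and of finitely many one-ended groups. By Kurosh's theorem, the one-ended factors are unique.

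Alvarez and Gaboriau \cite{AG} transported the uniqueness half to measured group theory. There the role of the one-ended groups is played by the \dfn{measurably freely indecomposable} (\MFI) groups, and their source of examples is the following criterion: a non-amenable group with $\beta_1=0$ is \MFI. Their theorems start from a group which is given as a free product of such pieces. We are concerned here with the existence half. Is a group with $\beta_1>0$ assembled from finitely many subgroups with $\beta_1=0$, and in what way? Surface groups show that a genuine free product is too much to ask for. We show that relative hyperbolicity is the right substitute.

Call a group \dfn{$\ell^2$-indecomposable} if it is infinite, not virtually cyclic, and has $\beta_1=0$. Such a group is either amenable or \MFI.

\begin{theorem}[Canonical decomposition]\label{th: decomposition}
Let $\Gamma$ be a finitely presented group which is sofic or has the Haagerup property, and whose finite subgroups have bounded order. Then:
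\begin{enumerate}
\item every $\ell^2$-indecomposable subgroup is contained in a unique maximal one; the maximal ones are finitely generated and form finitely many conjugacy classes, with representatives $P_1,\dots,P_r$;
\item $\Gamma$ is hyperbolic relative to $P_1,\dots,P_r$;
\item $\beta_k(\Gamma)=\sum_i\beta_k(P_i)$ for every $k\geq 2$.
\end{enumerate}
\end{theorem}

All three items hold for a free product of the $P_i$ with a free group. For such a free product, $\beta_1$ counts the factors and the free generators, minus one. It turns out to be a count in general, namely a relative Euler characteristic.

\begin{theorem}[Atiyah's problem in degree one]\label{th: Atiyah}
Let $\Gamma$ be a finitely presented group which is sofic or has the Haagerup property. If the orders of its finite subgroups divide $N$, then
\begin{equation}
\beta_1(\Gamma)\in\tfrac1N\Z .
\end{equation}
In particular, $\beta_1(\Gamma)$ is an integer when $\Gamma$ is torsion-free.
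\end{theorem}

This applies for instance to every finitely presented torsion-free residually finite group. The strong Atiyah conjecture predicts such a restriction for the kernels of all matrices over $\Z\Gamma$ (see \cite[Ch.~10]{Luc02}). It has been proved under structural assumptions: for Linnell's class \cite{Lin93} and for locally indicable groups \cite{JL20}, among others, and in recent preprints for torsion-free subgroups of hyperbolic groups \cite{Hyp26} and for various graphs of groups \cite{Gog26}. Theorem~\ref{th: Atiyah} concerns a single number. On the other hand it needs no given geometry, hierarchy or order on $\Gamma$, and nothing is assumed about the Atiyah conjecture for the $P_i$.

Part of Theorem~\ref{th: decomposition} survives without any bound on torsion.

\begin{corollary}\label{cor: rel hyp}
A finitely presented group with $\beta_1>0$ which is sofic or has the Haagerup property is hyperbolic relative to finitely many subgroups of infinite index. This holds in particular for sofic groups of deficiency at least $2$.
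\end{corollary}

The closest earlier result is due to Osin \cite{Osi15}, building on Peterson--Thom \cite{PT11}: a finitely presented group with $\beta_1>0$ which maps onto $\Z$ is acylindrically hyperbolic. He asked whether the map onto $\Z$ can be dispensed with \cite[Problem~3.3]{Osi15}. For our groups it can, and the conclusion is much stronger. Finite presentation is necessary, as there are finitely generated residually finite torsion groups with $\beta_1>0$ \cite{LO11}. For one-relator groups, statements in the spirit of Theorem~\ref{th: decomposition} and of the next corollary were conjectured by Louder--Wilton \cite{LW22}.

\begin{corollary}\label{cor: hyperbolic}
Let $\Gamma$ be as in Theorem~\ref{th: decomposition}. If $\Gamma$ has no finitely generated $\ell^2$-indecomposable subgroup, then it is word hyperbolic, and $\beta_k(\Gamma)=0$ for $k\geq2$.
\end{corollary}

In the Measure Equivalence (ME) class of the free groups, the Haagerup property is automatic.

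\begin{corollary}\label{cor: ME}
Let $\Gamma$ be a finitely presented torsion-free group which is ME with $\mathbf F_2$. Then $\Gamma$ is hyperbolic relative to amenable subgroups, and it is ME with generalized index $1$ with some $\mathbf F_n$.
\end{corollary}

Our main result is Theorem~\ref{th: main}, from which all of the above is deduced in Section~\ref{sect: corollaries}. Although the statements are deterministic, the proof goes through measure preserving actions. We first remove a sparse invariant random set of edges from the Cayley graph, so that the \emph{finite} cuts of what remains account for almost all of $\beta_1$ (Theorem~\ref{th: finite cuts}). These cuts are organized into random trees (Section~\ref{sect: patched}). Taken all together, the trees define a boundary on which $\Gamma$ acts geometrically finitely, and whose points are separated by functions of finite energy. A length--area estimate then kills the relative $\ell^2$-cohomology above degree one.

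We do not know whether the results hold for all finitely presented groups. Soficity or the Haagerup property is used exactly once, in Proposition~\ref{prop: countable}.

\section{Dirichlet Functions}

\subsection{Generalities}

The following is in force up to Section~\ref{sect: proof main}.

\begin{framework}\label{framework}
Let\\
-- $\Gamma$ be a finitely presented group, sofic or with the Haagerup property, such that $\beta:=\beta_1(\Gamma)>0$;\\
-- $X$ be its Cayley graph for a finite symmetric generating set $S\not\ni1$, so large that filling in the triangles of $X$ gives a simply connected complex.
\end{framework}

We write $\dist$ for the word metric and $\ell^2(X)$ for the space of real antisymmetric square summable functions on the edges. A function $u:\Gamma\to\R$ is \dfn{Dirichlet} if its gradient $du$ lies in $\ell^2(X)$. These gradients form the closed subspace $D$ of cochains which vanish around every triangle, and $\dim D=1+\beta$.

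A \dfn{random} object is one defined measurably and equivariantly over a free probability measure preserving action of $\Gamma$. For a random closed subspace $V\subset\ell^2(X)$, the von Neumann dimension is
\begin{equation}\label{eq: dim}
\dim V=\tfrac12\sum_{s\in S}\E\,R_V(1,s),\qquad R_V(e):=\sup\{\theta(e)^2:\theta\in V,\ \|\theta\|\leq1\}.
\end{equation}
We use its standard properties freely (see \cite{Gab02,Luc02}). In particular, imposing continuous linear conditions indexed by a random set of intensity $\iota$ (mean number per vertex) lowers a dimension by at most $\iota$.

Define $b(x)\in D$ by $\langle du,b(x)\rangle=u(x)-u(1)$. The map $b$ is equivariant for the affine isometric action $g\cdot\xi=g\xi+b(g)$. The vector $b(x)-b(y)$ is the free unit current between $x$ and $y$ \cite[Ch.~9]{LP16}. It has modulus at most $1$ on every edge. If it has modulus at least $c>0$ on an edge with endpoint $z$, then
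\begin{equation}\label{eq: Thomson}
\|b(x)-b(z)\|\leq c^{-1}\|b(x)-b(y)\|.
\end{equation}
Indeed, in a finite graph the current is acyclic, hence an average of paths without cancellation. The paths through the given edge, stopped at $z$, form a flow of strength at least $c$ dominated by the current. Apply Thomson's principle and exhaust $X$.

\subsection{Points at Finite Distance}

Let $\BB\subset D$ be the set of weak limits of bounded sequences $b(x_n)$. A Dirichlet function extends to $a\in\BB$ by $u(a)=u(1)+\langle du,a\rangle=\lim u(x_n)$. This extension commutes with truncations and with products of bounded functions. For $a,a'\in\BB$, the \dfn{potential} of $a'-a$ is the function $v$ with $dv=a'-a$ and $v(a)=0$. It has least energy among the functions with the same values at $a$ and $a'$. By truncation, $0\leq v\leq v(a')=\|a'-a\|^2$.

\begin{lemma}\label{lem: orthogonal}
If $a_n\to a$ and $a'_n\to a'$ weakly in $\BB$, and $a\neq a'$, then $\langle a_n-a,a'_n-a'\rangle\to0$.
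\end{lemma}
Proof: The potentials $v_n$ of $a_n-a$ are uniformly bounded and tend to $0$ pointwise. Let $0\leq u\leq1$ be Dirichlet, with $u(a)=1$ and $u(a')=0$. By the Leibniz rule and dominated convergence, $\|d(uv_n)\|\leq\|dv_n\|+o(1)$. Also $\langle d(uv_n),dv_n\rangle=u(a_n)v_n(a_n)=\|dv_n\|^2+o(1)$. Hence $\|d(uv_n)-dv_n\|\to0$. Finally $\langle d(uv_n),a'_n-a'\rangle=u(a'_n)v_n(a'_n)\to0$.\endofproof

By dominated convergence we may choose $\lambda_k\to\infty$ so fast that, with
\[
\Phi(t)=t^2+\sum_{k\geq1}\lambda_k^{-1}\bigl(1-e^{-\lambda_kt^2}\bigr),\qquad q(x,y)=\sum_{e}\Phi\bigl(b(x)(e)-b(y)(e)\bigr),
\]
$q(x,y)$ is finite for adjacent $x,y$. Observe that $\Phi(t)/t^2\to\infty$ as $t\to0$. The kernel $q$ is invariant and conditionally negative definite. Thus $\sqrt q$ satisfies the triangle inequality and $q$ is finite everywhere. \emph{If $\Gamma$ has the Haagerup property, we add to $q$ a proper invariant conditionally negative definite kernel.}

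\begin{definition}
Let $\Omega\subset\BB$ be the set of weak limits of sequences $b(x_n)$ such that $x_n\to\infty$ in $\Gamma$ and $q(1,x_n)$ is bounded.
\end{definition}

The set $\Omega$ is $\Gamma$-invariant. For a free product of infinite Kazhdan groups, it contains the fixed points of the factors. In general, its points have at least infinite approximate stabilizers.

\begin{lemma}[Recurrence]\label{lem: recurrence}
For $\omega\in\Omega$ and $\zeta>0$, there are infinitely many $g\in\Gamma$ with $\|g\cdot\omega-\omega\|<\zeta$.
\end{lemma}
Proof: Write $\omega=\lim b(x_n)$ as in the definition, and let $v_n$ be the potential of $b(x_n)-\omega$. Testing against the indicator function of $x_n$ gives $\|dv_n\|^2\geq1/|S|$. Fix $0<\eta<1/|S|$. By Fatou's lemma, $\sum_e\Phi(dv_n(e))$ is bounded. So there is $c>0$ such that, for all $n$, the edges with $|dv_n|<c$ contribute at most $\eta$ to $\|dv_n\|^2$. The other edges form a finite non-empty set. Let $y_n$ be one of their endpoints at which $v_n$ is least. The function $w_n=\min(v_n,v_n(y_n))$ has zero gradient on these edges, whence
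\begin{equation}\label{eq: low}
v_n(y_n)=w_n(x_n)-w_n(\omega)=\langle dw_n,dv_n\rangle\leq\eta .
\end{equation}
We have $y_n\to\infty$, since $dv_n\to0$ pointwise. The sequence $b(y_n)$ is bounded, by (\ref{eq: Thomson}) applied to $b(x_n)-b(x_m)$ with $m$ large.

Pass to a subsequence such that $a_n:=y_n^{-1}\cdot\omega\to a$ and $a'_n:=b(y_n^{-1}x_n)\to a'$ weakly. All these points lie in the weak closure of one bounded subset of $b(\Gamma)$, hence in $\BB$. As $a'-a$ has modulus at least $c$ on an edge at $1$, we have $a\neq a'$. By Lemma~\ref{lem: orthogonal},
\[
\|a-a_n\|^2=\langle a-a_n,a'_n-a_n\rangle+o(1)=v_n(y_n)+\langle a,a'-a\rangle+o(1).
\]
If $v$ is the potential of $a'-a$, then $\langle a,a'-a\rangle=v(a)-v(1)\leq0$. So $\limsup\|a-a_n\|^2\leq\eta$ by (\ref{eq: low}). Therefore $\|y_my_n^{-1}\cdot\omega-\omega\|=\|a_n-a_m\|\leq3\sqrt\eta$ for all large $m,n$.\endofproof

\begin{proposition}\label{prop: countable}
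For every $\eps>0$ there is a closed invariant subspace $D_0\subset D$ of codimension at most $\eps$ such that $u(\Omega)$ is countable whenever $du\in D_0$.
\end{proposition}
Proof: In the Haagerup case $\Omega$ is empty, so assume that $\Gamma$ is sofic. For $0<\eta<1/3$, let $W_\eta$ be the closed span of the differences $\omega-\omega'$ of points of $\Omega$ with $\|\omega-\omega'\|<\eta$. Since $\Omega$ is separable, $u(\Omega)$ is countable when $du\perp W_\eta$. It is thus enough to prove that
\begin{equation}\label{eq: log bound}
\dim W_\eta>3\delta>0\quad\Longrightarrow\quad 1\leq 2\cdot3^{|S|}\,(3\eta)^{\delta}.
\end{equation}
As in L\"uck's approximation theorem, this will come from the integrality of a determinant.

a) Let $X'$ run through a sofic approximation of $X$ by finite labelled graphs of degree at most $|S|$, and let $n$ be the number of vertices of $X'$. For a finitely supported $1$-chain $a$ of $X$, let $xa$ be its copy based at a vertex $x$ of $X'$; it is defined for all but $o(n)$ vertices. Let $\Pi$ be the projection onto $D$, and $\Pi'$ the projection onto the orthogonal complement of the boundaries of the triangles of $X'$.

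These are the kernel projections of the operators $\Delta,\Delta'$ given by $\partial_2\partial_2^*$. The spectral measures of $\Delta'$ converge weakly to that of $\Delta$, and so do their atoms at $0$, by L\"uck approximation for sofic groups \cite{ES05}. So one polynomial in $\Delta$, resp.\ $\Delta'$, approximates both $\Pi$ and, eventually, $\Pi'$ in normalized Hilbert--Schmidt norm. Two facts follow. First, $\|\Pi'(xa)\|\to\|\Pi a\|$ in probability over $x$. Second, for finitely many chains $a$, the singular value distribution of the family of all $\Pi'(xa)$ converges to that of the family of all translates of the $\Pi a$.

b) Assume $\dim W_\eta>3\delta$. Choose $\omega_1,\dots,\omega_{2N}\in\Omega$ with $\|\omega_{2j-1}-\omega_{2j}\|<\eta$, and $\sigma>0$, such that the family of translates of these $N$ differences has singular values $>2\sigma$ on a subspace of dimension $>3\delta$. We then choose a small $\vartheta>0$, and after it a small $\zeta>0$.

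Take finitely supported chains $a_l$ with $\|\Pi a_l-\omega_l\|<\zeta$. By a), the family
\[
t_{x,j}=\Pi'(xa_{2j-1}-xa_{2j})
\]
eventually has more than $3\delta n$ singular values $>\sigma$. By Lemma~\ref{lem: recurrence} there are arbitrarily large finite sets $G_l\ni1$ of elements moving $\omega_l$ by less than $\zeta$. If they are large enough, there is a set $\Lambda$ of at most $\vartheta n$ vertices of $X'$ which meets every $xG_l$. (Take a random set of density $\vartheta/2$, and add the vertices $x$ for which it fails.) Pick $g\in G_l$ with $xg\in\Lambda$, and let $z_{x,l}$ be the copy at $x$ of a fixed path from $1$ to $g$. For all but $o(n)$ vertices $x$,
\[
\|\Pi'z_{x,l}+\Pi'(xg\,a_l)-\Pi'(xa_l)\|\leq4\zeta .
\]
Let $W'$ be spanned by the $\Pi'(ya_l)$, $y\in\Lambda$. Its dimension is at most $r:=\lceil2N\vartheta n\rceil$. After discarding $o(n)$ vertices, the vectors
\[
\xi_{x,j}=\Pi'(z_{x,2j-1}-z_{x,2j})
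\]
are within $8\zeta$ of $t_{x,j}+W'$, hence within $2\eta$ of $W'$. Their norms are bounded by a constant $C$ depending only on the $\omega_l$. Their rank is at least
\[
3\delta n-r-64N\zeta^2\sigma^{-2}n-o(n)\geq k:=\lceil2\delta n\rceil .
\]

c) Select $k$ independent vectors $\xi_{x,j}$, and let $s_1\geq\dots\geq s_k$ be their singular values. We have $\sum_is_i^2\leq C^2k$ and $\sum_{i>r}s_i^2\leq4\eta^2k$. For small $\vartheta$ we have $r\leq k/2$, and the inequality of arithmetic and geometric means gives
\[
s_1\cdots s_k\leq(C^2k/r)^{r/2}\,(8\eta^2)^{(k-r)/2}\leq2^n(3\eta)^{\delta n}.
\]
Now take the $k$ corresponding chains $z_{x,2j-1}-z_{x,2j}$, together with a maximal independent family of boundaries of triangles. These are independent integer vectors, so they span a volume at least $1$. That volume is at most $3^{|S|n}s_1\cdots s_k$. This proves (\ref{eq: log bound}).\endofproof

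\subsection{Finite Cuts}

A function $\ell:\Gamma\to\Z$ divides $\Gamma$ into \dfn{layers}. An edge is \dfn{good} if its endpoints lie in the same layer, and \dfn{bad} otherwise. Let $G$ be the spanning subgraph of good edges. Let $F\subset\ell^2(G)$ be the closed span of the restrictions to $G$ of the $d1_A$, where $A\subset\Gamma$ has finite boundary in $G$.

\begin{theorem}\label{th: finite cuts}
For every $\eps>0$ there is a random $\ell$ such that the expected number of bad edges at a vertex is at most $\eps$, and $\dim F\geq1+\beta-\eps$.
\end{theorem}
Proof: Let $f$ be the centered Gaussian field on $\Gamma$ with covariance $e^{-\kappa q}$, and let $\ell=\lfloor f/\tau\rfloor$. (Multiply by a Bernoulli shift to make the action free.) We choose, in this order, a small $\tau$, a large $J$, a space $D_0$ of very small codimension $\eps'$ as in Proposition~\ref{prop: countable}, and a small $\kappa$. The expected number $\alpha$ of bad edges at $1$ tends to $0$ with $\kappa$.

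Let $V(f)$ be the space of those $du\in D_0$ which vanish on every edge having both endpoints in layers of index at most $\ell(1)-2$.

a) Let $D^j$ be the space of elements of $D$ supported on the edges inside the layer $j$. If $\theta\in D$ vanishes on the bad edges, its restriction to a layer still vanishes around every triangle. Hence $\sum_j\dim D^j\geq1+\beta-\alpha$. Now $D^j\cap D_0\subset V(f)$ for $j=\ell(1)$, and for the other values of $j$ the elements of $D^j$ vanish on the edges at $1$. Summing over $|j|\leq J$, we get
\begin{equation}\label{eq: a}
\tfrac12\sum_{s}\E\,R_{V(f)}(1,s)\geq1+\beta-\alpha-(2J+1)\eps'-|S|\,\mathbb P(|\ell(1)|>J).
\end{equation}

b) Let $f'=f+3\tau e^{-\kappa q(1,\cdot)}$, with layers $\ell'$. The shift has Cameron--Martin norm $3\tau$, so the laws of $f$ and $f'$ are within $3\tau$ in total variation. As $0\leq R_V\leq1$,
\begin{equation}\label{eq: b}
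\E\,R_{V(f')}(1,s)\geq\E\,R_{V(f)}(1,s)-3\tau .
\end{equation}

c) Put $j=\ell(1)$, so that $\ell'(1)=j+3$. Let $du\in V(f')$, and let $\theta$ be its restriction to the edges inside the layer $\{\ell=j\}$. We claim that $\theta\in F$.

A vertex $x$ of this layer with $e^{-\kappa q(1,x)}\leq1/3$ has $\ell'(x)\leq j+1$. So $q(1,\cdot)$ is bounded on the support of $\theta$. Let $A_t=\{\ell=j,\ u>t\}$. If $A_t$ has infinite boundary in $G$, then a sequence of its boundary edges converges to some $\omega\in\Omega$, and $u(\omega)=t$ because $du$ tends to $0$ at infinity. This happens for countably many $t$ only. On $G$ we have $\theta=\int d1_{A_t}\,dt$ and $|\theta|=\int|d1_{A_t}|\,dt$. By Fubini's theorem, any vector orthogonal to $F$ is orthogonal to $\theta$. This proves the claim.

Consequently $R_F(1,s)\geq R_{V(f')}(1,s)$ whenever the edge $(1,s)$ is good. Together with (\ref{eq: dim}), (\ref{eq: a}) and (\ref{eq: b}), this proves the theorem.\endofproof

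A \dfn{cut} of a component $K$ of $G$ is a partition $\{A,K\setminus A\}$ with finite non-empty boundary. Its \dfn{size} is the number of boundary edges. Two cuts of $K$ \dfn{cross} if their four corners (intersections of sides) are non-empty, and are \dfn{nested} otherwise. The next lemma is the argument of Dicks--Dunwoody \cite[II.2]{DD89}, carried out measurably.

\begin{lemma}\label{lem: nested}
There is a random family of cuts, pairwise nested in each component, whose gradients span a dense subspace of $F$.
\end{lemma}
Proof: Call a cut thin if its gradient is not a linear combination of gradients of smaller cuts. Both sides of a thin cut are connected. An edge lies in finitely many such cuts of size at most $k$ \cite{TW93}. A thin cut which crosses $A$ uses an edge of any given finite connected subgraph containing the boundary of $A$. So crossing is a locally finite relation on the thin cuts of size at most $k$. By \cite{KST99} we can choose measurably, by induction, a maximal nested family $\NN_k\supset\NN_{k-1}$ of them.

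Assume that $\NN_{k-1}$ spans the cuts of size $<k$, and that some cut $A$ of size $k$ is not spanned by $\NN_k$. Such a cut is thin. Choose it to cross as few members of $\NN_k$ as possible. By maximality it crosses some $B\in\NN_k$, of size $l$. As $B$ is thin, each of its sides contains a corner of size at least $l$. The sizes of two opposite corners add up to at most $k+l$, so each side of $B$ also contains a corner of size at most $k$. These two corners and $B$ span $A$. But a member of $\NN_k$ which crosses a corner must cross $A$, and $B$ crosses no corner. So the two corners are spanned by $\NN_k$, a contradiction.\endofproof

\section{Theorems \`a la Bowditch after \cite{Ger09}}\label{sect: tools}

We collect what we need about relatively hyperbolic groups. For $0<\lambda<1$, the \dfn{Floyd completion} of $\Gamma$ is its completion for the path metric in which an edge at distance $n$ from $1$ has length $\lambda^n$. It is compact, and $\Gamma$ acts on it as a convergence group \cite{Kar03}. The convergence property passes to equivariant quotients. A convergence group with exactly two limit points is virtually cyclic, and one with more is non-amenable \cite{Tuk94}.

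Let $P_1,\dots,P_r$ be finitely generated subgroups. The \dfn{cusped graph} $H$ of Groves--Manning \cite{GM08} is a locally finite graph, obtained from a Cayley graph of $\Gamma$ by attaching a combinatorial horoball to each coset $gP_i$. We take this Cayley graph to contain $X$. A horoball contains one copy of its coset at each depth $n\geq1$. The group $\Gamma$ acts properly on $H$, with finitely many orbits of vertices at each depth. Relative hyperbolicity means that $H$ is Gromov hyperbolic (see \cite{Hru10} for the equivalence of the various definitions).

\begin{theorem}[Gerasimov \cite{Ger09}, Yaman \cite{Yam04}]\label{th: Gerasimov}
Let $\Gamma\sqcup Z$ be a metrizable compactification of $\Gamma$ which is an equivariant quotient of a Floyd completion. Assume that $|Z|\geq3$ and that $\Gamma$ acts cocompactly on the pairs of distinct points of $Z$. Then $\Gamma$ is hyperbolic relative to finitely many infinite, finitely generated subgroups of infinite index, and $Z$ is equivariantly homeomorphic to $\partial H$.
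\end{theorem}

In this situation $\Gamma\sqcup Z$ is the closure of $\Gamma$ in $H\cup\partial H$, because in both spaces the limit of a sequence of group elements is its attracting point. We also use the following standard facts.
\begin{enumerate}
\item[(H1)] Each horoball accumulates at a single point of $\partial H$. For a metric on the compact space $H\cup\partial H$, only finitely many horoballs have diameter above any given positive bound. A subgroup with a single limit point is conjugate into some $P_i$.
\item[(H2)] For large $n$, the part of depth at least $n$ of each horoball is convex \cite[Lem.~3.26]{GM08}.
\item[(H3)] In the Rips complex $Y$ of $H$ with a large enough parameter, every non-empty set of vertices with a given quasiconvexity constant spans a contractible subcomplex. This is Rips's argument; see \cite[III.$\Gamma$.3.23]{BH99}.
\end{enumerate}

\section{Patched Trees}\label{sect: patched}

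The trees below play the role of a Bass--Serre tree. The group does not act on any one of them, but it permutes them.

\subsection{Definition and Existence}

A \dfn{path} in a tree is a finite geodesic, viewed as a sequence of edges. The \dfn{star} of a vertex is the union of the edges at that vertex.

\begin{definition}[Patched tree]\label{def: patched}
Consider a tree $T$ with distinct pendant edges $t_x$ ($x\in\Gamma$), a \dfn{position} map $p$ from the edges to $\Gamma$ with $p(t_x)=x$, and an indexed family of subtrees, each with at least one edge, called \dfn{patches}. Write $[x,y]$ for the path from $t_x$ to $t_y$. Distances between edges and diameters of paths are measured in $\Gamma$, through $p$. Let $D(T)$ be the space of real functions $\psi$ on the set of patches such that $\sum_t\osc_t(\psi)^2<\infty$, where $\osc_t$ is the oscillation over the patches containing the edge $t$.

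We say that $T$ is an \dfn{$m$-patched tree} if:
\begin{enumerate}
\item[(P1)] $p$ is at most $m$-to-one, each edge lies in at most $m$ patches, and each star lies in a patch;
\item[(P2)] the path from an edge $t$ to $t_{p(t)}$ has diameter at most $m$; for adjacent $x,y$, the path $[x,y]$ has diameter at most $m$ or lies in a patch;
\item[(P3)] a path which lies in two patches has diameter at most $m$;
\item[(P4)] two patches with a common edge are separated by a function of $D(T)$.
\end{enumerate}
\end{definition}

For $\psi\in D(T)$, we denote by $u_\psi$ any function of the form $u_\psi(x)=\psi(C_x)$, where $C_x$ is a patch containing $t_x$. Say that a patch $C$ is \dfn{$r$-close} to $x$ if it has an edge with position within $r$ of $x$. In that case, by (P1) and (P2), $C$ is joined to $C_x$ by a chain of boundedly many patches, consecutive ones sharing an edge at bounded distance from $x$. Hence $u_\psi$ is Dirichlet, and for each $r$
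\begin{equation}\label{eq: close}
\sum_{x\in\Gamma}\ \sum_{C\ r\text{-close to }x}|\psi(C)-u_\psi(x)|^2<\infty .
\end{equation}

\begin{proposition}\label{prop: existence}
For every $\eps>0$ there are $m$ and a $\Gamma$-invariant family $\TT$ of $m$-patched trees such that the closed span of the $du_\psi$, for $T\in\TT$ and $\psi\in D(T)$, has dimension at least $1+\beta-\eps$.
\end{proposition}
Proof: Apply Theorem~\ref{th: finite cuts} with a small $\eps_0$, and then Lemma~\ref{lem: nested}. Keep only the family $\NN$ of those cuts whose boundary has diameter at most $L$ in $X$. For large $L$, it still spans a space of dimension at least $1+\beta-2\eps_0$. An edge lies in the boundary of boundedly many cuts of $\NN$.

a) \emph{The tree.} Let $B$ be the set of endpoints of the bad edges. Let $K$ run through the components of $G$, and $Q$ through those of the subgraph induced on $B$. Each edge and each triangle of $X$ lies in some $K$ or in some $Q$. Consider the bipartite graph having one edge from $K$ to $Q$ for each component of $K\cap Q$. By simple connectivity and the Mayer--Vietoris sequence, it is a tree. In particular, each non-empty $K\cap Q$ is connected.

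The cuts of $\NN$ in $K$ are the edges of a tree $T_K$. It comes with a map $\nu$ from $K$ to its vertices, such that the cuts separating $x$ from $y$ form the path from $\nu(x)$ to $\nu(y)$ \cite[II.1]{DD89}. As the position of a cut, choose equivariantly an endpoint of one of its boundary edges. Attach a pendant edge $t_x$ at $\nu(x)$ for each $x$. The edges defined so far are called \dfn{ordinary}. Now add a vertex for each $Q$. Whenever $K\cap Q\neq\emptyset$, pick any $x\in K\cap Q$ and join $Q$ to $\nu(x)$ by an edge with position $x$. The result is a tree $T$. These last choices need not be equivariant.

The \dfn{basic subtrees} are the stars in $T$ of the vertices of the $T_K$, and the subtrees $T_Q$ spanned by $\{t_x:x\in Q\}$. Each $Q$ meets at least two components $K$, so $T_Q$ contains the star of the vertex $Q$. A cut of $K$ lies in $T_Q$ only if it has a boundary edge in $K\cap Q$, so an edge lies in boundedly many basic subtrees. An edge which is not ordinary lies in the same two basic subtrees as the corresponding $t_x$. The patches will be unions of basic subtrees, and (P1), (P2) follow.

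b) \emph{The patches.} Fix a large $M$. Start from the trivial equivalence relation on the basic subtrees, and regard the union of each class as a patch. At each step, merge all pairs of classes which have more than $M$ common ordinary edges, and all pairs which violate (P4). Take unions at limit ordinals. This process involves only ordinary edges, and is equivariant.

Let $\iota<\infty$ be the intensity of the triples $(t,O,O')$ where $t$ is an ordinary edge common to the basic subtrees $O,O'$. The intensity of the triples with $O$ and $O'$ equivalent increases at each effective step. So the process stops at a countable ordinal. Then (P4) holds, and two patches have at most $2M$ common edges.

c) \emph{Proof of (P3).} Let $v$ be a vertex of $T_K$. We claim that the edges at $v$ of any patch are connected to one another by steps of length at most $2L$, through edges at $v$ of that patch.

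If $xy$ is an edge of $K$, all the positions along $[x,y]$ are within $L$ of $x$. Following a path in $K$ and recording on which side of $v$ its vertices lie proves the claim for the star of $v$. A path in $K\cap Q$ does the same for $T_Q$. Any other basic subtree has at most one edge at $v$. Finally, consider a chain of basic subtrees in which consecutive ones share an edge. A stretch of the chain which avoids $v$ stays on one side of $v$. So two successive members containing $v$ share an edge at $v$. This proves the claim. The same argument shows that only the class of $T_Q$ can contain two edges at the vertex $Q$.

Let a path lie in two patches. It has at most $2M$ edges, and its interior vertices $v$ belong to trees $T_K$. At each of them, one of the two patches is not the class of the star of $v$, and so has at most $2M$ edges at $v$. Hence consecutive edges of the path are within $4ML$, and (P3) follows.

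d) \emph{The dimension.} Choose equivariantly a side $A$ of each cut. For $a\in\ell^2(\NN)$, consider the cochain $\sum a_A\,d1_A$ on $G$. Require it to vanish on the good edges with both endpoints in $B$. These conditions have intensity at most $|S|\eps_0$. Its extension by $0$ to $X$ then vanishes around every triangle. So it is the gradient of a Dirichlet function $u$, constant on each $Q$.

The function $u$ extends from $K$ to the vertices of $T_K$, with increments $a_A$. Give the value $u(v)$ to the star of $v$, and the value $u(Q)$ to $T_Q$. The oscillations of these values at the edges are square summable. We want the values to remain constant on the classes throughout the process b). This is automatic when a merger is due to (P4), or when the two classes have infinitely many common edges. Every other merger requires one linear condition, and accounts for more than $M$ triples which become equivalent at that step. These conditions have total intensity at most $\iota/M$.

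When all the conditions hold, $u=u_\psi$ for some $\psi\in D(T)$. The closure of the space of these $du$ has dimension at least $1+\beta-(2+|S|)\eps_0-\iota/M$. Let $\TT$ consist of the trees obtained from an invariant conull set of samples, with all possible choices in a).\endofproof

\subsection{Properties of Patched Trees}

Fix an $m$-patched tree $T$. Let $C$ be a patch and $v$ a vertex of $C$. The \dfn{branch} of $C$ at $v$ is the set of edges outside $C$ whose projection to $C$ is $v$. If it is non-empty, the star of $v$ lies in another patch, so $C$ has finitely many edges at $v$ by (P3). A patch which meets the branch is either contained in it, or contains one of these edges.

\begin{lemma}\label{lem: patches separated}
Functions of $D(T)$ can take arbitrary values on any finite set of patches. Two distinct patches are simultaneously $r$-close to finitely many points only.
\end{lemma}
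Proof: The bounded functions of $D(T)$ form a unital algebra, and $D(T)$ is stable under truncation. So for the first assertion it suffices to separate two patches $C,C'$. By (P4) we may assume that they have no common edge. Then $C'$ lies in the branch of $C$ at some $v$. By (P4) there is $\psi$ with $\psi(C)=0$ and equal to $1$ on the other patches containing an edge of $C$ at $v$. Redefine $\psi$ to be $1$ on the patches contained in the branch. The oscillation is now $0$ in the branch and unchanged elsewhere. The second assertion follows from the first and (\ref{eq: close}).\endofproof

The next definition is modelled on the transition points of relatively hyperbolic geometry \cite{Hru10}.

\begin{definition}
A path is \dfn{private} to a patch $C$ if $C$ is the only patch containing it. An edge $t$ of a path $\gamma$ is \dfn{$C$-deep} if $\gamma$ has two subpaths private to $C$, one ending with $t$ and one starting with $t$. An edge which is $C$-deep for no $C$ is \dfn{transient}.
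\end{definition}

\begin{lemma}\label{lem: deep}
Let $\gamma$ be a path.
\begin{enumerate}
\item If $t$ is $C$-deep, then $C$ is determined by either of the two halves of $\gamma$ issuing from $t$.
\item The edges of a run of consecutive deep edges are all $C$-deep for the same $C$. This patch also contains the edges of $\gamma$ adjacent to the run.
\item If $\gamma$ lies in a patch, each transient edge is within $m$ of its first or last edge.
\end{enumerate}
\end{lemma}
Proof: Two subpaths issuing from $t$ in the same direction are nested, whence 1. Let $t$ be $C$-deep and let $t'$ be the next edge. Either the private subpath starting with $t$ contains $t'$, or $t$ lies in $C$ only, and then $C$ contains the stars at both ends of $t$. So $t'\in C$, and a subpath ending with $t'$ is private to $C$. This gives 2. Item 3 follows from (P3).\endofproof

\begin{lemma}[Thin triangles]\label{lem: thin}
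Let $x,y,w\in\Gamma$ be distinct. Each transient edge $t$ of $[x,y]$ is within $2m$ of a transient edge of $[x,w]$ or of $[w,y]$.
\end{lemma}
Proof: Let $e_x,e_y,e_w$ be the three edges at the center of the tripod. By symmetry, assume that $t$ lies in the leg of $x$, and let $\sigma$ be the path from $t$ to $e_x$. Suppose that all the edges of $[x,w]$ and $[w,y]$ within $2m$ of $t$ are deep in these paths. Then $t$ is $C$-deep in $[x,w]$ for some $C$. As $t$ is transient in $[x,y]$,
\begin{equation}\label{eq: not private}
\text{no subpath issuing from $t$ towards $y$ is private to $C$.}
\end{equation}
Hence $\sigma e_w\subset C$, and $\sigma$ lies in two patches. So the edges of $\sigma$ are within $m$ of $t$, and they are $C$-deep in $[x,w]$. By items 2 and 1 of Lemma~\ref{lem: deep},
\begin{equation}\label{eq: ew}
\text{if $e_w$ is within $2m$ of $t$, it is $C$-deep in $[x,w]$ and in $[w,y]$.}
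\end{equation}

We have $e_y\in C$. This is clear if $C$ contains the star of the center. Otherwise $e_xe_w$ lies in two patches, so (\ref{eq: ew}) applies, and $e_y\in C$ by Lemma~\ref{lem: deep}. By (\ref{eq: not private}), $\sigma e_y$ lies in two patches. So $e_y$ is within $m$ of $t$, and it is $C'$-deep in $[w,y]$ for some patch $C'$, which contains $e_w$. Again by (\ref{eq: not private}), $C'\neq C$. Then $e_we_y$ lies in two patches, so (\ref{eq: ew}) applies, and Lemma~\ref{lem: deep} gives $C'=C$. This is a contradiction.\endofproof

\section{Peripheral Decomposition}

Let $\Gamma=P_1*\dots*P_r*\mathbf F_n$, with $P_i$ infinite. The $\ell^2$-homology of $\Gamma$ relative to the $P_i$ is then concentrated in degree one, where its dimension is the integer $r+n-1$. Our main theorem says that, up to an arbitrarily small part of $\beta_1$, every group as in Framework~\ref{framework} behaves in this way.

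\begin{theorem}\label{th: main}
Let $\Gamma$ be as in Framework~\ref{framework}, and let $0<\eps<\beta_1(\Gamma)$. Then $\Gamma$ is hyperbolic relative to infinite, finitely generated subgroups $P_1,\dots,P_r$ ($r\geq0$) of infinite index, such that:
\begin{enumerate}
\item $\sum_i\beta_1(P_i)\leq\eps$;
\item $\beta_1(\Gamma)-\sum_i\beta_1(P_i)$ is an integer combination of inverses of orders of finite subgroups of $\Gamma$;
\item $\beta_k(\Gamma)=\sum_i\beta_k(P_i)$ for every $k\geq2$;
\item every $\ell^2$-indecomposable subgroup is conjugate into some $P_i$.
\end{enumerate}
\end{theorem}

It is proved in Section~\ref{sect: proof main}.

\begin{question}
Does Proposition~\ref{prop: countable}, and with it Theorem~\ref{th: main}, hold for every finitely presented group?
\end{question}

\begin{question}
Can one take $\eps=0$ without a bound on torsion, as in Dunwoody's accessibility theorem?
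\end{question}

\section{Proofs}

\subsection{Preliminaries}

Fix $\TT$ and $m$ as in Proposition~\ref{prop: existence}. For $x\neq y$ in $\Gamma$, let $I(x,y)$ consist of $x$, $y$, and the positions of the transient edges of $[x,y]$ in \emph{all} the trees of $\TT$. This assignment is symmetric and equivariant. By Lemma~\ref{lem: thin}, $I(x,y)$ lies in the $2m$-neighborhood of $I(x,w)\cup I(w,y)$. If $x,y$ are adjacent, it lies within $m+1$ of $x$, by (P2) and Lemma~\ref{lem: deep}.

We turn these data into a boundary, in the manner of Gerasimov's construction of the Floyd map \cite{Ger12}. Choose $\lambda<1$ with $\lambda^{-2m}\leq\sqrt2$, and put
\[
\rho(x,y)=\lambda^{\dist(1,I(x,y))},\qquad\rho(x,x)=0 .
\]
Then $\rho(x,y)\leq\sqrt2\max(\rho(x,w),\rho(w,y))$, so $\rho$ is within a bounded factor of a metric \cite[III.H.3.21]{BH99}. Let $\Gamma\sqcup Z$ be the completion. The points of $\Gamma$ are isolated, and $\Gamma$ acts by bi-Lipschitz maps. An edge at distance $n$ from $1$ has length $O(\lambda^n)$, so $\Gamma\sqcup Z$ is an equivariant quotient of the Floyd completion.

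Let $a_n\to a$ and $b_n\to b$, where $a_n,b_n\in\Gamma$ and $a,b\in Z$. If $a=b$, the sets $I(a_n,b_n)$ leave every finite set. If $a\neq b$, infinitely many of them contain a common point $z$, and then $\rho(z^{-1}a_n,z^{-1}b_n)=1$. Thus \emph{$\Gamma$ acts cocompactly on the pairs of distinct points of $Z$}.

\begin{proposition}\label{prop: separation}
For $a\neq b$ in $Z$, there are $T\in\TT$ and $\psi\in D(T)$ such that $0\leq u_\psi\leq1$, $u_\psi=0$ near $a$, and $u_\psi=1$ near $b$.
\end{proposition}
Proof: a) Take $a_n\to a$ and $b_n\to b$. The sets $I(a_n,b_n)$ meet a fixed ball about $1$, of radius $R$. Choose $k$ so large that $a_k$, $b_k$ and all the $I(a_k,a_n)$, $I(b_k,b_n)$, $n>k$, avoid the ball of radius $R+4m$. In some $T\in\TT$, the path $[a_k,b_k]$ has a transient edge in the ball of radius $R$. Apply Lemma~\ref{lem: thin} twice and pass to a subsequence. We get an edge $t$ of $T$ which is transient in every $[a_n,b_n]$, and is always traversed in the same direction.

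Pass to a further subsequence. Then either the paths from $t$ to $t_{a_n}$ converge to a ray, or they leave a fixed vertex $v$ through pairwise distinct edges. Say that $a$ is \dfn{carried} by the patch $C$ if $C$ contains a tail of the ray, resp.\ the star of $v$. In the second case $a$ is always carried. Do the same for $b$. The points $a$ and $b$ are not carried by the same patch, since otherwise $t$ would eventually be deep, by (P3).

b) Let $a'_n\to a$ be any other sequence in $\Gamma$. A given edge is transient in $[a'_n,a_n]$ for finitely many $n$ only.

\emph{If $a$ is not carried, then $t_{a'_n}$ eventually lies beyond any given edge $e$ of the ray.} Otherwise each finite segment of the ray starting at $e$ is a run of deep edges in some $[a'_n,a_n]$, and so lies in a patch. As finitely many patches contain $e$, one of them would carry $a$.

\emph{If $a$ is carried by $C$, then $t_{a'_n}$ eventually avoids the branch of $C$ at any given vertex $v'$.} Otherwise, for infinitely many $n$, the path $[a'_n,a_n]$ reaches $v'$ through an edge $e_n\notin C$. In the case of a ray, it continues with a fixed segment in $C$ of diameter $>m$. In the case of a vertex $v$, we have $v\neq v'$, and it continues with the segment from $v'$ to $v$ and then with an edge of $C$ whose position tends to infinity. In both cases the fixed segment is eventually a run of deep edges. By Lemma~\ref{lem: deep}, one patch contains this run and the two adjacent edges. By (P3) this patch is $C$, contradicting $e_n\notin C$.

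c) If $a$ is carried by $C$, let $\Sigma_a=\{C\}$. Otherwise choose an edge $e$ of the ray which lies in no patch containing $t$, and let $\Sigma_a$ be the set of patches containing $e$. Define $\Sigma_b$ likewise. These two finite sets are disjoint. By Lemma~\ref{lem: patches separated}, take $\psi\in D(T)$ equal to $-1$ on $\Sigma_a$ and to $2$ on $\Sigma_b$, and truncate it to $[0,1]$. If $a$ is carried by $C$, then for all but finitely many edges of $C$, every patch containing the edge now has value $0$. Likewise for $b$.

If $a$ is not carried, let $N_a$ be the set of edges beyond $e$. If $a$ is carried by $C$, let $N_a$ be the union of all but finitely many branches of $C$, omitting in particular those at the endpoints of the exceptional edges. Define $N_b$ likewise. By omitting finitely many more branches, we arrange that $N_a\cap N_b=\emptyset$, that $N_b$ contains no edge of a patch carrying $a$, and conversely. Indeed, if only $a$ is carried, $N_b$ lies in a single branch of $C$. If both are carried, we omit the branches at the vertices of the intersection of the two patches, which is finite by (P3), or of the segment joining them.

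Redefine $\psi$ to be $0$ on the patches contained in $N_a$, and $1$ on those contained in $N_b$. The other patches meeting $N_a$ already have value $0$, and those meeting $N_b$ have value $1$. So the oscillation is $0$ on $N_a\cup N_b$ and unchanged elsewhere, and $\psi\in D(T)$. By b), $u_\psi$ is eventually $0$ along every sequence tending to $a$. Likewise it is eventually $1$ along every sequence tending to $b$.\endofproof

\begin{lemma}\label{lem: cosets}
Let $P$ be an infinite subgroup of $\Gamma$. Assume that each coset $gP$ accumulates at a single point of $Z$, and that only finitely many cosets have diameter above any given positive bound in $\Gamma\sqcup Z$. Then for $T\in\TT$ and $\psi\in D(T)$ there are constants $c_{gP}$ such that
\[
\sum_{x\in\Gamma}|u_\psi(x)-c_{xP}|^2<\infty .
\]
\end{lemma}
Proof: Let $x\neq y$ lie in the same coset, and let $z\in I(x,y)$. Then $\rho(z^{-1}x,z^{-1}y)=1$. By the assumptions, $z^{-1}x$ or $z^{-1}y$ lies in a fixed finite set. So there is $r$, independent of $x,y$, such that every transient edge of $[x,y]$ is within $r$ of $x$ or of $y$.

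Consider the last edge of $[x,y]$ within $r$ of $x$, and from there on the first edge within $r$ of $y$. The edges strictly between them are deep. By Lemma~\ref{lem: deep}, or by (P1) if there are none, some patch is $r$-close to both $x$ and $y$.

Fix a non-principal ultrafilter on the coset. Finitely many patches are $r$-close to $x$, so one of them is $r$-close to almost every $y$. By Lemma~\ref{lem: patches separated}, this patch $C$ does not depend on the point $x$ of the coset. Put $c_{xP}=\psi(C)$ and apply (\ref{eq: close}).\endofproof

\subsection{Proof of Theorem~\ref{th: main}}\label{sect: proof main}

a) \emph{Relative hyperbolicity.} Suppose $|Z|=1$. By Lemma~\ref{lem: cosets} with $P=\Gamma$, all the $du_\psi$ lie in $d\,\ell^2(\Gamma)$. This space has dimension $1<1+\beta-\eps$, a contradiction. If $|Z|=2$, then $\Gamma$ is virtually cyclic, contradicting $\beta>0$. So Theorem~\ref{th: Gerasimov} applies. It provides the $P_i$ and the cusped graph $H$, with $\partial H=Z$.

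By (H1), Lemma~\ref{lem: cosets} applies to each $P_i$. Extend $u_\psi$ to $H$ by giving the value $c_{gP_i}$ to all the vertices of positive depth in the horoball of $gP_i$. The extension has square summable gradient on $H$. By (H1) again, the functions of Proposition~\ref{prop: separation} are still equal to $0$ near $a$ and to $1$ near $b$.

Let $Y$ be the Rips complex of $H$ with a large parameter, and let $Y_n$ be the subcomplex spanned by the vertices of depth at least $n$. Take $n$ large. By (H2) and (H3), $Y$ is contractible, and $Y_n$ is a disjoint union of contractible complexes, one for each horoball. There are finitely many orbits of simplices outside $Y_n$, and stabilizers are finite. So $C_*(Y,Y_n;\R)$ is a finite complex of finitely generated projective $\R\Gamma$-modules. Increasing $n$ changes it by a quasi-isomorphism, hence by a chain homotopy equivalence. Let $\beta_k^{\rm rel}$ be its $\ell^2$-Betti numbers. Since $\Gamma$ is infinite, $\beta_0^{\rm rel}=0$.

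Each extended $du_\psi$ is a square summable relative $1$-cocycle. Restriction to the edges of $X$ sends the relative $\ell^2$-coboundaries into $d\,\ell^2(\Gamma)$. Therefore, by Proposition~\ref{prop: existence},
\begin{equation}\label{eq: rel lower}
\beta_1^{\rm rel}\geq\beta-\eps .
\end{equation}

b) \emph{Let $c$ be a finitely supported relative $k$-cocycle. If $k\geq3$, it has a finitely supported relative primitive. If $k=2$, it has a square summable one.}

The proof combines the comparison of Bestvina--Mess \cite{BM91} between compactly supported cohomology and the boundary with the classical length--area estimate. We are free to increase $n$.

For a finite set $U$ of vertices, consider the subcomplex of $Y$ spanned by all the geodesics between points of $U$. It is contractible by (H3). The acyclic carrier theorem gives a chain map, carried by these subcomplexes, from the full simplex on the vertices of $H$ to $Y$, which is the identity on $Y$. Pulling back $c$, we extend it to an alternating cocycle $\tilde c$ on all $(k+1)$-tuples of vertices. Fix a metric on $H\cup\partial H$. Geodesics whose endpoints tend to the same boundary point leave every finite set. So there is $\delta>0$ such that $\tilde c$ vanishes on the tuples of diameter at most $3\delta$.

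By Proposition~\ref{prop: separation} and compactness, there are extended functions $u_1,\dots,u_J$ with values in $[0,1]$, and a finite set of vertices $V_0$, with the following property: for any two vertices outside $V_0$ at distance at least $\delta$, some $u_j$ is $0$ at one and $1$ at the other. Say that a vertex $x$ is compatible with $\chi\in\{0,1\}^J$ if $u_j(x)\neq1-\chi_j$ for all $j$. Choose a vertex $x_\chi\notin V_0$ compatible with $\chi$ if there is one, and put $x_\chi=1$ otherwise. For thresholds $s\in(0,1)^J$, define
\[
\pi_s(x)=x_\chi,\qquad\text{where }\chi_j=1\iff u_j(x)>s_j .
\]
The map $\pi_s$ moves each vertex outside $V_0$ by less than $\delta$. It is constant on the part of positive depth of each horoball. Order the vertices, and define $(k-1)$-cochains on $Y$ by
\begin{align*}
\theta_s(x_1,\dots,x_k)&=\tilde c(1,\pi_sx_1,\dots,\pi_sx_k),\\
h_s(x_1,\dots,x_k)&=\sum_{i=1}^k(-1)^i\,\tilde c(x_1,\dots,x_i,\pi_sx_i,\dots,\pi_sx_k).
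\end{align*}
The cone and prism formulas give $d\theta_s=\pi_s^*\tilde c$ and $dh_s=c-\pi_s^*\tilde c$. Thus $c=d(\theta_s+h_s)$.

All but finitely many simplices of $Y$ avoid $V_0$ and have diameter at most $\delta$. So the $h_s$ are supported in one finite set, and they are bounded uniformly in $s$. Increase $n$ so that they vanish on $Y_n$. The $\theta_s$ are uniformly bounded, and vanish on every simplex on which $\pi_s$ is not injective. In particular they vanish on $Y_n$.

Now choose $s$ uniformly at random. If $k\geq3$ and $\theta_s(\sigma)\neq0$, then $\pi_s$ takes at least three values on $\sigma$. So at least two different thresholds separate vertices of $\sigma$. The expected number of such simplices is at most
\[
\sum_{j\neq j'}\ \sum_{\sigma\notin Y_n}\osc_\sigma(u_j)\,\osc_\sigma(u_{j'}),
\]
which is finite by the Cauchy--Schwarz inequality. Hence $\theta_s$ has finite support for almost every $s$. If $k=2$, then
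\[
|\E\,\theta_s(x,y)|\leq{\rm const}\cdot\sum_j|u_j(x)-u_j(y)|,
\]
so $\E(\theta_s+h_s)$ is a square summable primitive of $c$. This proves b).

c) \emph{Items 1, 2 and 3.} The finitely supported relative cochains form a finite complex of finitely generated projective $\R\Gamma$-modules. By b) it is exact in degrees at least $3$. So it is the direct sum of a contractible complex and of $C^0\to C^1\to Z^2$, where $Z^2$ is the module of finitely supported $2$-cocycles. Tensoring with $\ell^2(\Gamma)$ gives the square summable cochains. We obtain that $\beta_k^{\rm rel}=0$ for $k\geq3$, and that $Z^2$ is dense in the space of square summable $2$-cocycles. By b) again, $\beta_2^{\rm rel}=0$. The Euler--Poincar\'e formula now reads
\begin{equation}\label{eq: Euler}
\beta_1^{\rm rel}=-\sum_{\sigma}\frac{(-1)^{\dim\sigma}}{|{\rm Stab}(\sigma)|},
\end{equation}
where $\sigma$ runs through the orbits of simplices outside $Y_n$.

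The complex $Y$ has $\ell^2$-Betti numbers $\beta_k(\Gamma)$, and $Y_n$ has $\ell^2$-Betti numbers $\sum_i\beta_k(P_i)$ \cite[Th.~6.54]{Luc02}. We have $\beta_0(P_i)=0$. The long exact sequence of the pair and the additivity of the dimension give item 3, and
\[
\beta_1(\Gamma)=\beta_1^{\rm rel}+\sum_i\beta_1(P_i).
\]
Items 1 and 2 follow from (\ref{eq: rel lower}) and (\ref{eq: Euler}).

d) \emph{Item 4.} Let $\Lambda$ be $\ell^2$-indecomposable and not conjugate into any $P_i$. By Section~\ref{sect: tools}, it is non-amenable and has two distinct limit points $a,b\in Z$. Let $u$ be the function given by Proposition~\ref{prop: separation}. For $h\in\Lambda$, the function $x\mapsto u(xh)-u(x)$ lies in $\ell^2(\Lambda)$, and this defines a cocycle. Since $\Lambda$ is non-amenable with $\beta_1(\Lambda)=0$, we have $H^1(\Lambda,\ell^2(\Lambda))=0$ \cite[Cor.~2.4]{PT11}. So the restriction of $u$ to $\Lambda$ is the sum of a constant and of a square summable function. But it takes both values $0$ and $1$ infinitely often, a contradiction.\endofproof

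\subsection{Proof of the Corollaries}\label{sect: corollaries}

\noindent-- Proof of Theorems~\ref{th: decomposition} and~\ref{th: Atiyah}. If $\beta_1(\Gamma)=0$, then $\Gamma$ is finite, virtually cyclic or $\ell^2$-indecomposable, and there is nothing to prove. Otherwise let $N$ be a common multiple of the orders of the finite subgroups. By items 1 and 2 of Theorem~\ref{th: main}, $\beta_1(\Gamma)$ is within $\eps$ of $\frac1N\Z$ for every $\eps>0$. This proves Theorem~\ref{th: Atiyah}.

Now apply Theorem~\ref{th: main} with $\eps<1/N$. The sum $\sum_i\beta_1(P_i)$ lies in $\frac1N\Z\cap[0,\eps]$, so it vanishes. Virtually cyclic subgroups may be removed from a peripheral structure \cite[Th.~2.40]{Osi06}, and their $\ell^2$-Betti numbers vanish. The remaining $P_i$ are $\ell^2$-indecomposable, and distinct conjugates of them have finite intersection. By item 4, their conjugates are exactly the maximal $\ell^2$-indecomposable subgroups, and every $\ell^2$-indecomposable subgroup lies in exactly one of them.\endofproof

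\noindent-- Corollary~\ref{cor: rel hyp} is contained in Theorem~\ref{th: main}, because $\beta_1$ is at least the deficiency minus $1$. Corollary~\ref{cor: hyperbolic} is the case $r=0$ of Theorem~\ref{th: decomposition}.\endofproof

\noindent-- Proof of Corollary~\ref{cor: ME}. The group $\Gamma$ has the Haagerup property and admits a treeable free probability measure preserving action \cite{Gab05}. The restriction of this action to each $P_i$ of Theorem~\ref{th: decomposition} is treeable, with $\beta_1=0$. So it is hyperfinite \cite[Prop.~6.10]{Gab02}, and $P_i$ is amenable. By the proportionality of $\ell^2$-Betti numbers under Measure Equivalence \cite{Gab02} and Theorem~\ref{th: Atiyah}, $n=1+\beta_1(\Gamma)$ is an integer, at least $2$. The group $\Gamma$ is ME with $\mathbf F_n$. The generalized index is $1$, since the two groups have the same non-zero $\beta_1$.\endofproof

\end{document}
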